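\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Homeo}{\mathsf{Homeo}}
\newcommand{\Fix}{\mathsf{Fix}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}{Question}

\begin{document}

\title{Simple left-orderable groups with free proper subgroups}
\author{Claude}
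\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finitely generated simple left-orderable groups in which every proper subgroup is free. More generally, we embed every countable left-orderable group $P$ in a $2$-generated simple left-orderable group whose proper subgroups are free products of a free group and of conjugates of subgroups of $P$. We deduce that finitely generated simple left-orderable groups exist in every cohomological dimension $d\ge 2$. To our knowledge these are the first examples of finite dimension, and the first that do not contain Thompson's group $F$. Our groups also act minimally on the circle, and in that setting ``free'' cannot be improved to ``cyclic''.
\end{abstract}

\maketitle

\section{Introduction}

A countable group embeds in $\Homeo_+(\R)$ exactly when it is \emph{left-orderable}, that is, when it carries a total order preserved by left translations (see \cite{GOD}). Rhemtulla asked whether such a group can be finitely generated and simple \cite[Problem 2.14]{BGKM}. Hyde and Lodha \cite{HL} showed that it can, and Matte Bon and Triestino \cite{MBT} found a conceptual source of examples, the groups $\mathsf{T}(\varphi)$ of piecewise linear homeomorphisms of suspension flows. Since then, Hyde and Lodha \cite{HL2} have obtained finitely presented examples, and Darbinyan and Steenbock \cite{DaS} have embedded every countable left-orderable group in a finitely generated simple one.

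All these groups owe their simplicity to commutator arguments involving elements with disjoint supports. They contain Thompson's group $F$, hence free abelian groups of every finite rank, and their cohomological dimension is infinite. In this paper we show that none of these features is imposed by orderability. We give a construction of a different nature, in which \emph{all} proper subgroups can be described.

\subsection{Free proper subgroups}
Ol'shanskii \cite{Ol} constructed torsion-free \emph{Tarski monsters}: infinite simple groups whose proper subgroups are cyclic. The small cancellation quotients used for this purpose need not preserve left-orderability. Our first result is a counterpart for groups acting on the line.

\begin{introthm}\label{t-free}
There exist continuum many pairwise non-isomorphic $2$-generated simple left-orderable groups in which every proper subgroup is free.
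\end{introthm}

Thus a finitely generated simple subgroup of $\Homeo_+(\R)$ need not contain $\Z^2$, and its amenable subgroups can all be cyclic. Recall that a group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. The groups of Theorem \ref{t-free} are minimal among left-orderable groups which are not locally indicable.

\subsection{An embedding theorem}
Theorem \ref{t-free} comes from the case $P=\{1\}$ of the next result, which is in the spirit of the embedding theorem of Obraztsov \cite{Ob}.

\begin{introthm}\label{t-embed}
Every countable left-orderable group $P$ is a malnormal subgroup of a $2$-generated simple left-orderable group $G$, such that every proper subgroup of $G$ is a free product of a free group and of conjugates of subgroups of $P$.
\end{introthm}

In other words, every proper subgroup of $G$ is isomorphic to a subgroup of $P*F_2$. Unlike the embeddings of \cite{DaS}, this one also keeps track of the integral cohomological dimension.

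\begin{introcor}\label{c-dim}
The group $G$ in Theorem \ref{t-embed} can be chosen with $\cd G=\max\{2,\cd P\}$. In particular, for every $d\ge 2$ there exists a $2$-generated simple left-orderable group of cohomological dimension $d$.
\end{introcor}

The value $d=1$ is excluded by the Stallings--Swan theorem.

\subsection{Actions on the circle}
For an infinite minimal system $\varphi$, the group $\mathsf{T}(\varphi)$ fixes a point whenever it acts on the circle \cite{MBT}. Our groups behave in the opposite way.

\begin{introthm}\label{t-circle}
The groups constructed for Theorems \ref{t-free} and \ref{t-embed} admit faithful minimal actions on the circle.
\end{introthm}

\begin{rem}
For groups acting minimally on the circle, ``free'' cannot be replaced by ``cyclic'' in Theorem \ref{t-free}. Indeed a minimal action of a perfect group has no invariant probability measure, so the group contains a non-abelian free subgroup, by a theorem of Margulis \cite{Mar}.
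\end{rem}

\subsection{The construction}
The group $G$ is an amalgam $A*_CB$, where $A=P*F_\infty$, and $B$ and $C$ are free of infinite rank. Simple amalgams of free groups go back to Camm \cite{Camm}, and finitely presented ones to Burger and Mozes \cite{BM}. We build $C$ three generators at a time, so that in the limit
\[\langle k,\,L\cap C\rangle=A\]
for every $k\in A\setminus C$ and every non-cyclic subgroup $L\le B$ not contained in $C$, with a similar property for subgroups of $A$. We also arrange that non-trivial elements fix finitely many vertices of the Bass--Serre tree. These two properties give the description of subgroups, and then simplicity and finite generation.

To order $G$, we need invariant orders on the coset spaces $C\backslash A$ and $C\backslash B$. The main point of the proof is that this condition can be preserved while adjoining to $C$ a free generator taken from a \emph{prescribed} subgroup (Proposition \ref{p-loop}). For this we use ordered versions of the graphs of Stallings \cite{St} and Ivanov \cite{Iv}. Ordered cycles are closely related to the stackings of Louder and Wilton \cite{LW}, and to the relative stackings constructed by Chen and Lodha \cite{CL} in free products of left-orderable groups.

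\subsection{Further questions}
Two natural strengthenings of Theorem \ref{t-free} are beyond our method, and we leave them open.

\begin{ques}
Is there a left-orderable Tarski monster?
\end{ques}

Our groups contain non-abelian free subgroups by construction. A positive answer would settle in the negative a question of Linnell \cite[Problem 2.35]{BGKM}.

\begin{ques}
Is there a finitely presented simple left-orderable group of finite cohomological dimension?
\end{ques}

Our examples are not finitely presented (Remark \ref{r-fp}).

\section{Preliminaries on relatively convex subgroups}\label{s-prelim}

All orders in this paper are total. An \emph{ordered $A$-set} is an ordered set with a right action of the group $A$ by increasing bijections. In such a set, an orbit which is not a single point has no maximum and no minimum, and an element $g$ has the same fixed points as $g^n$ for $n\neq0$.

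A subgroup $C\le A$ is \emph{relatively convex} if $C\backslash A$ admits an $A$-invariant order. It is then \emph{root-closed}: if $g^n\in C$ and $n\ne 0$, then $g\in C$. Passing to inverses, we see that $A$ is left-orderable if and only if its trivial subgroup is relatively convex.

\begin{lem}\label{l-union}
The union $C$ of an increasing sequence $(C_n)$ of relatively convex subgroups is relatively convex.
\end{lem}
\begin{proof}
Fix an invariant order on each $C_n\backslash A$, and a non-principal ultrafilter $\omega$ on $\N$. For $Cg\neq Ch$, set $Cg<Ch$ if $C_ng<C_nh$ for $\omega$-almost every $n$. This does not depend on the representatives, and defines an invariant order.
\end{proof}

An \emph{initial segment} of an ordered set is a downward closed subset.

\begin{lem}[Insertion Lemma]\label{l-insert}
Let $X$ and $Y$ be ordered $A$-sets, and let $\iota$ be an equivariant map from $Y$ to the set of initial segments of $X$. The order of $X$ extends to an invariant order $\prec$ on $X\sqcup Y$ such that, for $x\in X$ and $y,y'\in Y$,
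\begin{itemize}
\item $x\prec y$ if and only if $x\in\iota(y)$;
\item $y\prec y'$ if and only if $\iota(y)\subsetneq\iota(y')$, or $\iota(y)=\iota(y')$ and $y<y'$.
\end{itemize}
\end{lem}
\begin{proof}
For $x\in X$ put $\iota(x)=\{x'\in X\colon x'\le x\}$. Compare two elements of $X\sqcup Y$ by inclusion of their images under $\iota$. In a fibre of $\iota$, put first the element of $X$, if there is one, and then the elements of $Y$ in their own order.
\end{proof}

We will use two known results. For the first one, see also \cite[Theorem 14]{ADS}.

\begin{thm}[Bludov and Glass \cite{BG}]\label{t-BG}
If $A$ and $B$ are left-orderable and $C$ is relatively convex in both, then $A*_CB$ is left-orderable.
\end{thm}

Consider a free product of left-ordered groups $P_i$, $i\in\N$. A \emph{letter of type $i$} is an element $p\in P_i\setminus\{1\}$, and we write $\sgn p=\pm1$ for its sign. A word is \emph{reduced} if consecutive letters have different types. If $g=p_1\cdots p_n$ is reduced, with types $i_1,\ldots,i_n$, set
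\[\tau(g)=\sum_{j=1}^n\sgn p_j+\sum_{j=1}^{n-1}\sgn(i_{j+1}-i_j).\]

\begin{thm}[Dicks and \v{S}uni\'c \cite{DiS}]\label{t-DS}
The set $\{g\colon\tau(g)>0\}$ is the positive cone of a left order on the free product.
\end{thm}

\section{Ordered graphs and their first properties}\label{s-graphs}

In this section and the next, $A$ is the free product of an infinite sequence $(P_i)_{i\in\N}$ of non-trivial countable left-ordered groups, called its \emph{factors}. A reduced word is \emph{cyclically reduced} if its first and last letters have different types.

A subgroup of $A$ is \emph{pure} if it meets every conjugate of a factor trivially; pure subgroups are free. A subgroup is \emph{large} if it is neither cyclic nor conjugate into a factor. Since $A$ is torsion-free, the usual ping-pong argument on its Bass--Serre tree shows that every large subgroup contains a pure subgroup of rank two.

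Let $X$ be a right $A$-set on which every factor acts freely. We associate with it a bipartite graph $\cG(X)$. Its vertices are the \emph{points} of $X$ and, for every $i$, the $P_i$-orbits, called \emph{hubs of type $i$}. Each point is joined to the hubs that contain it. A path going from $x$ to $xp$ through a hub is labelled by the letter $p$. In this way the reduced (that is, non-backtracking) paths from a given point to points of $X$ correspond to reduced words. We often denote a path and its label by the same symbol. Note that $\cG(A)$ is the Bass--Serre tree of $A$.

\begin{dfn}
An \emph{$A$-graph} is a finite bipartite graph $\Gamma$, with vertices called points and hubs, such that:
\begin{itemize}
\item every hub $h$ has a type $i$, and its neighbours are identified with a non-empty subset of a free transitive right $P_i$-set $O_h$;
\item every point has at most one neighbour of each type.
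\end{itemize}
We write $Y_i(\Gamma)$ for the disjoint union of the sets $O_h$ over all hubs of type $i$. We say that $\Gamma$ is \emph{ordered} if its points are given an order whose restriction to the points lying in $Y_i(\Gamma)$ extends to a $P_i$-invariant order on $Y_i(\Gamma)$, for every $i$.
\end{dfn}

Let $\Gamma$ be a connected $A$-graph with a base point $o$. Complete each hub $h$ to the whole of $O_h$, and then repeatedly attach a new free $P_i$-orbit at each point which has no neighbour of type $i$. This produces a transitive $A$-set, whose graph is obtained from $\Gamma$ by attaching trees. The stabiliser $C$ of $o$ consists of the labels of closed paths at $o$. It is pure and naturally isomorphic to $\pi_1(\Gamma,o)$, and we write $C=\pi(\Gamma,o)$. Thus $\Gamma\subset\cG(C\backslash A)$, and every cyclically reduced closed path of $\cG(C\backslash A)$ lies in $\Gamma$. Every finitely generated pure subgroup arises in this way, and $\Gamma$ can be enlarged inside $\cG(C\backslash A)$ by finitely many paths starting at $o$, without changing $C$.

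\begin{lem}\label{l-finite}
If $C\le A$ is finitely generated and pure, every $g\neq1$ fixes finitely many points of $C\backslash A$.
\end{lem}
\begin{proof}
Up to conjugation, $g$ is a letter or a cyclically reduced word. In the first case it fixes no point, and in the second its fixed points lie in $\Gamma$.
\end{proof}

A finite union of paths between points of an ordered $A$-set is an ordered $A$-graph. The next lemma is a converse.

\begin{lem}[Completion Lemma]\label{l-complete}
Let $\Gamma$ be a connected ordered $A$-graph, and $C=\pi(\Gamma,o)$. Then the order of $\Gamma$ extends to an invariant order on $C\backslash A$.
\end{lem}
\begin{proof}
Recall that two orders which agree on the intersection of their domains extend to an order on the union. Hence we can order the set $Y$ obtained by completing the hubs, so that $P_i$ preserves the order of the subset $Y_i=Y_i(\Gamma)$.

Now suppose that we attach a free orbit $yP_i$ at a point $y\in Y\setminus Y_i$. Give it a $P_i$-invariant order, and apply the Insertion Lemma to the $P_i$-sets $Y_i$ and $yP_i$, with $\iota(yp)=\{z\in Y_i\colon z<y\}p$. The resulting order agrees with the previous one on $Y_i\cup\{y\}$, so the two extend to an order on $Y\cup yP_i$. After countably many such steps we obtain $C\backslash A$, with an order preserved by every factor.
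\end{proof}

\begin{lem}[Welding Lemma]\label{l-weld}
The following operations produce ordered $A$-graphs.
\begin{enumerate}[(i)]
\item Taking the disjoint union of two ordered $A$-graphs, with all points of the first below all points of the second.
\item Identifying two consecutive points of an ordered $A$-graph, if no type occurs among the neighbours of both.
\item Taking a segment labelled by a reduced word, with its points increasing along the segment.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), order the sets $Y_i$ by the same rule. In (ii), the identification changes neither the sets $Y_i$ nor the order of the points lying in them. For (iii), a segment with one letter is ordered, because an invariant order on $O_h$ can be reversed. The general case follows from (i) and (ii).
\end{proof}

We end this section by constructing ordered cycles. For a cyclically reduced word $w$ with types $i_1,\ldots,i_n$, set $\tau^\circ(w)=\tau(w)+\sgn(i_1-i_n)$. The next lemma is all we need; compare the more general results of \cite{CL}.

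\begin{lem}\label{l-balanced}
Let $w$ be a cyclically reduced word which is not a proper power. If $\tau^\circ(w)=0$, then $\langle w\rangle$ is relatively convex.
\end{lem}
\begin{proof}
Edge stabilisers of the tree $\cG(A)$ are trivial, so the stabiliser of an end is cyclic. Since $w$ is not a proper power, the stabiliser of its attracting end is $\langle w\rangle$. Let $g\notin\langle w\rangle$. The sequences $(w^m)$ and $(gw^n)$ converge to different ends. Hence there is $r$ such that, for $m,n>r$, the geodesic from $w^m$ to $gw^n$ passes through $w^r$ and then through $gw^r$. Its label, the reduced form of $w^{-m}gw^n$, therefore begins with $w^{-1}$ and ends with $w$. Increasing $m$ or $n$ by one changes the value of $\tau$ by $\pm\tau^\circ(w)=0$. So $\tau(w^{-m}gw^n)$ is a non-zero constant for large $m$ and $n$.

For distinct cosets, set $\langle w\rangle g<\langle w\rangle h$ if $\tau(w^{-m}gh^{-1}w^n)>0$ for all large $m$ and $n$. This relation is well defined and $A$-invariant, and it is an order by Theorem \ref{t-DS}.
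\end{proof}

We say that a connected $A$-graph $\Delta$ is a \emph{branching core} if all its vertices have degree at least two and it is not a circle. We use the following well-known property of such finite graphs:
\begin{equation}\label{e-nb}
\text{for all oriented edges $e,f$, some reduced path starts with $e$ and ends with $f$.}
\end{equation}

\begin{lem}\label{l-cycle}
A branching core contains arbitrarily long cyclically reduced closed paths $w$ such that $\langle w\rangle$ is relatively convex.
\end{lem}
\begin{proof}
Fix an oriented edge $e$ starting at a point, and let $M$ be the set of labels of cyclically reduced closed paths starting with $e$. It is closed under concatenation, and $\tau^\circ$ is additive on it. By \eqref{e-nb}, every reduced path is a subpath of a path in $M$. The number of reduced paths of length $n$ is unbounded, so the words in $M$ are not all powers of a single word, and two of them do not commute.

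If $\tau^\circ$ vanishes on $M$, let $u,v\in M$ be two such words. Otherwise take $u\in M$ with $\tau^\circ(u)\ne0$. Extending the path $u^{-n}$ by fixed paths at both ends, we get $v\in M$ with $\tau^\circ(v)=-n\tau^\circ(u)+O(1)$. For large $n$ the numbers $\tau^\circ(u)$ and $\tau^\circ(v)$ have opposite signs, so that $u$ and $v$ have no common positive power and do not commute.

In both cases there are arbitrarily large $p,q\ge2$ for which $w=u^pv^q$ satisfies $\tau^\circ(w)=0$. By the theorem of Lyndon and Sch\"utzenberger \cite{LS}, an equality of words $u^pv^q=z^r$ with $p,q,r\ge2$ forces $u$ and $v$ to commute. So $w$ is not a proper power as a word. Being cyclically reduced, it is not a proper power in $A$, and Lemma \ref{l-balanced} applies.
\end{proof}

\section{Enlarging a relatively convex subgroup}\label{s-enlarge}

\begin{dfn}
A subgroup of $A$ is \emph{admissible} if it is finitely generated, pure and relatively convex. Let $C\le C'$ be admissible, with $C$ a free factor of $C'$. An element of $C'$ is \emph{new} if it is not conjugate in $C'$ to an element of $C$. Given a finite set $\Sigma\subset A$, we say that $C'$ is a \emph{$\Sigma$-extension} of $C$ if $C'\cap\Sigma=C\cap\Sigma$ and no new element is conjugate in $A$ to an element of $\Sigma$.
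\end{dfn}

Note that a $\Sigma$-extension of a $\Sigma$-extension is again a $\Sigma$-extension.

\begin{prop}\label{p-loop}
Let $C\le A$ be admissible, let $K\le A$ be a large subgroup not contained in $C$, and let $\Sigma\subset A$ be finite. Then there exists $y\in K\setminus\{1\}$ such that $\langle C,y\rangle=C*\langle y\rangle$ is a $\Sigma$-extension of $C$.
\end{prop}
\begin{proof}
Fix an invariant order on $X=C\backslash A$, with base point $o$. The orbit $oK$ is infinite. By Lemma \ref{l-finite}, a pure subgroup of $K$ of rank two moves some point of this orbit, so one of its $K$-conjugates moves $o$. We may therefore assume that $K$ is pure of rank two.

Let $\Delta\subset\cG(K\backslash A)$ be the union of the cyclically reduced closed paths. It is a branching core. Choose a point $z_0=Kg$ of $\Delta$ and set $x_0=og$, so that $\pi(\Delta,z_0)=g^{-1}Kg$ does not fix $x_0$. Let $\Gamma\subset\cG(X)$ be a connected $A$-graph with $\pi(\Gamma,o)=C$, containing the paths from $o$ labelled by $g$ and by the elements of $\Sigma$.

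\smallskip
\emph{Step 1: a high leaf.} For a point $z$ of $\Delta$, set
\[Z_z=\{x_0\alpha\colon\alpha\text{ is a path in $\Delta$ from $z_0$ to $z$}\}\subset X.\]
This is an orbit of $\pi(\Delta,z)$ with more than one point, so it has no maximum. Let $\xi_z$ be the smallest initial segment containing it. If $\gamma$ is a path in $\Delta$ from $z$ to $z'$, then $Z_z\gamma=Z_{z'}$, and hence
\begin{equation}\label{e-xi}\xi_z\gamma=\xi_{z'}.\end{equation}
Let $\xi$ be the largest of the finitely many segments $\xi_z$. Let $U$ be the set of those $x\in\xi$ which exceed all points of $\Gamma$ lying in $\xi$, and belong to no $\xi_z$ other than $\xi$. Then $U$ is upward closed in $\xi$, it meets $Z_z$ whenever $\xi_z=\xi$, and $x_0\notin U$.

Choose a shortest path $\alpha$ in $\Delta$ from $z_0$ such that $x_1:=x_0\alpha\in U$, and let $z_1$ be its endpoint. Note that $\xi_{z_1}=\xi$. Let $\Gamma_1\subset\cG(X)$ be the union of $\Gamma$ with the path labelled $\alpha$ from $x_0$. The earlier points of this path lie in $\xi\setminus U$. Therefore $x_1$ has degree one in $\Gamma_1$, and it is the largest point of $\Gamma_1$ lying in $\xi$.

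\smallskip
\emph{Step 2: a cycle with a low leaf.} By Lemma \ref{l-cycle}, take a cyclically reduced closed path $w$ in $\Delta$, based at a point $z$, which is longer than all elements of $\Sigma$ and such that $X'=\langle w\rangle\backslash A$ has an invariant order. Let $\Lambda_0\subset\cG(X')$ be the circle labelled $w$ at the base point $o'$. Consider the set of points $o'\beta$, where $\beta$ is a path in $\Delta$ from $z$ to a point. It contains the points of $\Lambda_0$. It is a union of orbits of non-cyclic subgroups, whereas point stabilisers in $X'$ are cyclic, so it has no minimum. Choose a shortest $\beta$ such that $o'\beta$ is below all points of $\Lambda_0$. The union of $\Lambda_0$ with the path labelled $\beta$ from $o'$ is an ordered $A$-graph, whose least point $o'\beta$ has degree one.

By \eqref{e-nb} there is a path $\gamma$ in $\Delta$, possibly trivial, such that $\alpha\gamma\beta^{-1}$ is a reduced path. Using the Welding Lemma, put an increasing segment labelled $\gamma$ below the previous graph, and weld its last point to $o'\beta$. We obtain an ordered $A$-graph $\Lambda$, whose only cycle is $\Lambda_0$. Its least point $x_2$ has degree one, and $\pi(\Lambda,x_2)$ is generated by
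\[\lambda=\gamma\beta^{-1}w\beta\gamma^{-1}\in\pi(\Delta,z_1).\]

\smallskip
\emph{Step 3: welding the two leaves.} By the Completion Lemma, the order of $\Lambda$ extends to an invariant order on $Y=\langle\lambda\rangle\backslash A$. By \eqref{e-xi}, the formula $\iota(x_2h)=\xi h$ defines an equivariant map from $Y$ to the initial segments of $X$, and sends every point of $\Lambda$ to one of the segments $\xi_z$. The Insertion Lemma gives an invariant order $\prec$ on $X\sqcup Y$, which makes $\Gamma_1\sqcup\Lambda$ an ordered $A$-graph. Since $x_1\in\xi$, we have $x_1\prec x_2$.

\begin{claim}
The points $x_1$ and $x_2$ are consecutive in $\Gamma_1\sqcup\Lambda$.
\end{claim}
\begin{proof}[Proof of Claim]
A point of $\Gamma_1$ between them would lie in $\xi$ and exceed $x_1$, which is impossible. Let $q$ be a point of $\Lambda$ with $x_1\prec q$. Then $x_1\in\iota(q)$, and $x_1\in U$ forces $\iota(q)=\xi=\iota(x_2)$. So $q$ and $x_2$ are compared as in $\Lambda$, where $x_2$ is the least point.
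\end{proof}

Since $\alpha\gamma\beta^{-1}$ is reduced, the hubs adjacent to $x_1$ and $x_2$ have different types. Welding these two points gives a connected ordered $A$-graph $\Gamma'$. By the Completion Lemma, $C'=\pi(\Gamma',o)$ is admissible. As $\Gamma'$ is the wedge of $\Gamma_1$ and $\Lambda$, we have
\[C'=C*\langle y\rangle,\qquad y=g\alpha\lambda\alpha^{-1}g^{-1}\in K.\]
The paths from $o$ labelled by $\Sigma$ lie in $\Gamma\subset\Gamma'$, so $C'\cap\Sigma=C\cap\Sigma$. Finally, the cyclic reduction of a loop representing a new element goes around $\Lambda_0$. It is thus too long to be conjugate to an element of $\Sigma$.
\end{proof}

The second way of enlarging $C$ is explicit, and relies on the fact that $A$ has infinitely many factors.

\begin{prop}\label{p-fresh}
Let $C\le A$ be admissible, let $k,x\in A\setminus C$, and let $\Sigma\subset A$ be finite. Then $C$ has a $\Sigma$-extension $C'=C*\langle y_1\rangle*\langle y_2\rangle*\langle y_3\rangle$, with $y_j\neq1$, such that:
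\begin{enumerate}[(i)]
\item $x=y_1^{-1}k^{-\varepsilon}y_3k^{\varepsilon}y_2^{-1}$ for some $\varepsilon=\pm1$;
\item every new element fixes only the base point of $C'\backslash A$.
\end{enumerate}
\end{prop}
\begin{proof}
Order $C\backslash A$, and replace $k$ by its inverse if necessary so that $o<ok$. Let $\Gamma\subset\cG(C\backslash A)$ be a connected $A$-graph with $\pi(\Gamma,o)=C$, containing the paths from $o$ labelled by $k$, $x$ and the elements of $\Sigma$. Choose letters $t_1,\ldots,t_4$ of four distinct types that do not occur in $\Gamma$, and set
\[y_1=t_1t_2,\qquad y_2=t_3t_4,\qquad y_3=k\,y_1xy_2\,k^{-1}.\]
Form $\Gamma'$ by attaching two \emph{short circles} labelled $y_1$ and $y_2$ at $o$, and a \emph{long circle} labelled $y_1xy_2$ at $ok$. Put the two added points of the short circles immediately above $o$. Put the added points of the long circle above all the others, increasing along the circle.

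With this order, $\Gamma'$ is an ordered $A$-graph. Indeed, the type of each $t_j$ occurs at exactly two hubs. Each has two neighbours, and those of one hub are below those of the other. The hubs of the remaining types belong to $\Gamma$ or to an increasing segment labelled $x$ placed above $\Gamma$. In both cases the required condition follows from the Welding Lemma. Hence $C'=\pi(\Gamma',o)$ is admissible and satisfies (i). As before $C'\cap\Sigma=C\cap\Sigma$ and $x\notin C'$. The cyclic reduction of a new element contains some $t_j^{\pm1}$, so $C'$ is a $\Sigma$-extension.

Suppose that a new element fixes two points. Its cyclic reduction then labels two closed paths in $\Gamma'$, which are at distinct points after reading any prefix. Each letter $t_j^{\pm1}$ can be read in $\Gamma'$ at exactly two places, one on a short circle and one on the long circle. So one of the two paths enters the long circle, and goes around it. After inverting and cyclically permuting the word, this path begins by reading $y_1xy_2$ from $ok$. Meanwhile the other path must read both $y_1$ and $y_2$ on the short circles, and in between it reads $x$ from $o$ to $o$. This contradicts $x\notin C'$.
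\end{proof}

\section{The group $G$}\label{s-group}

From now on we fix a countable left-orderable group $P$. Let $A$ be the free product of $P$ (omitted if trivial) with countably infinitely many copies of $\Z$, and let $B$ be the free product of countably infinitely many copies of $\Z$. The previous two sections apply to both. The purpose of this section is to prove the following.

\begin{prop}\label{p-main}
There is an amalgam $G=A*_CB$, with Bass--Serre tree $T$, such that:
\begin{enumerate}[(G1)]
\item the subgroup $C$ is pure and relatively convex in both $A$ and $B$;
\item if $L\le B$ is large and not contained in $C$, and $k\in A\setminus C$, then $\langle k,L\cap C\rangle=A$, and the same holds with $A$ and $B$ exchanged;
\item for every $g\in G\setminus\{1\}$, the set $\Fix(g)$ of vertices of $T$ fixed by $g$ is finite.
\end{enumerate}
\end{prop}

We construct an increasing sequence of free groups $\{1\}=C_0\le C_1\le\cdots$, with compatible embeddings as admissible subgroups of $A$ and of $B$. We identify $C_n$ with both images, and put $C=\bigcup_nC_n$.

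A \emph{task in $A$} is a triple $(L,k,x)$, where $L\le B$ is finitely generated and large, and $k,x\in A$. Tasks in $B$ are defined symmetrically. List all tasks in a sequence in which each occurs infinitely often. Step $n\ge1$ depends on a finite set $\Sigma_n\subset A\sqcup B$, which contains $\Sigma_{n-1}$ and a generating set of the subgroup $L$ of the $n$-th task (we start with $\Sigma_0=\emptyset$). One more condition on $\Sigma_n$ is imposed after Lemma \ref{l-chains}.

Suppose that the $n$-th task is a task $(L,k,x)$ in $A$, the other case being symmetric. If $k\in C_{n-1}$, or $x\in C_{n-1}$, or $L\le C_{n-1}$, set $C_n=C_{n-1}$. Otherwise we \emph{perform} the task. Proposition \ref{p-fresh} gives elements $y_1,y_2,y_3\in A$ which define a $(\Sigma_n\cap A)$-extension of $C_{n-1}$. Three applications of Proposition \ref{p-loop} give $l_1,l_2,l_3\in L$ such that $C_{n-1}*\langle l_1\rangle*\langle l_2\rangle*\langle l_3\rangle$ is a $(\Sigma_n\cap B)$-extension of $C_{n-1}$ in $B$. (The intermediate extensions do not contain $L$, because $\Sigma_n$ contains its generators.) We define $C_n$ by identifying $y_j$ with $l_j$. In $G$ we then have
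\begin{equation}\label{e-task}
x=l_1^{-1}k^{-\varepsilon}l_3k^{\varepsilon}l_2^{-1},\qquad l_1,l_2,l_3\in L\cap C.
\end{equation}

To control fixed sets we need some terminology. A \emph{chain in $C_n$} is a sequence $c_1,\ldots,c_r$ of non-trivial elements of $C_n$, together with elements $s_1,\ldots,s_{r-1}$ lying alternately in $A\setminus C_n$ and $B\setminus C_n$ (starting with either), such that $c_{j+1}=s_j^{-1}c_js_j$. Chains in $C$ are defined in the same way. Any term of a chain can be replaced by a conjugate in $C_n$ (respectively $C$), by adjusting the neighbouring elements $s_j$.

The \emph{age} of $c\in C_n\setminus\{1\}$ is the least $m$ such that $c$ is conjugate in $C_n$ to an element of $C_m$. It does not depend on $n$, since $C_n$ is a retract of $C_{n+1}$. An element of age $m$ is conjugate to a new element of the extension $C_{m-1}\le C_m$.

\begin{lem}\label{l-chains}
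A chain in $C_n$ has at most $2n$ terms. The terms of all chains in $C_n$ which start at a given element lie in finitely many conjugacy classes of $C_n$.
\end{lem}
\begin{proof}
Let $c$ be a term other than the first and the last, of age $m$. Say that step $m$ performs a task in $A$. One of the two neighbours of $c$ has the form $c'=scs^{-1}$, with $s\in A\setminus C_n$. Suppose that $c'$ has age at most $m$. After conjugating these two terms we have $c,c'\in C_m$, and $c$ is new. But $c$ fixes the point $C_ms\ne C_m$, contradicting Proposition \ref{p-fresh}(ii). Thus every interior term has a neighbour of greater age. It follows that the sequence of ages is the concatenation of a strictly decreasing and a strictly increasing sequence in $\{1,\ldots,n\}$, which proves the first assertion.

Given $c_j$, Lemma \ref{l-finite} leaves finitely many possibilities for the coset $s_jC_n$, hence for the conjugacy class of $c_{j+1}$. The second assertion follows from the first.
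\end{proof}

We can now finish specifying the sets $\Sigma_n$. Enumerate $A=\{g_1,g_2,\ldots\}$. We require that $\Sigma_{n+1}$ contain, both in $A$ and in $B$, a representative of each conjugacy class of $C_n$ that meets a chain in $C_n$ starting at one of $g_1,\ldots,g_n$. This is possible by Lemma \ref{l-chains}.

\begin{proof}[Proof of Proposition \ref{p-main}]
Property (G1) follows from Lemma \ref{l-union}. In particular $C$ contains no letter, so it is a proper subgroup of $A$ and of $B$.

For (G2) we may assume that $L$ is finitely generated. For every $x\in A\setminus C$ the task $(L,k,x)$ is performed, so $x\in\langle k,L\cap C\rangle$ by \eqref{e-task}. This is enough, as $A\setminus C$ generates $A$.

For (G3), an element fixing two vertices fixes an edge. So it suffices to consider $c\in C\setminus\{1\}$, which fixes the base edge $e$. Choose $n$ such that $c\in C_n\cap\{g_1,\ldots,g_n\}$.

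\begin{claim}
All terms of a chain in $C$ starting at $c$ have age at most $n$.
\end{claim}
\begin{proof}[Proof of Claim]
Otherwise let $c_{j+1}$ be the first term whose age $m$ exceeds $n$. After conjugating $c_2,\ldots,c_j$, the first $j$ terms form a chain in $C_n$. Hence $c_j$ is conjugate in $C$ to an element of $\Sigma_{n+1}\subset\Sigma_m$, and $c_{j+1}$ is conjugate to that element in $A$ or in $B$. This contradicts the fact that $C_m$ is a $\Sigma_m$-extension of $C_{m-1}$ on both sides.
\end{proof}

A segment of $T$ beginning with $e$ consists of edges $e,\,s_1e,\,s_1s_2e,\ldots$, with the $s_j$ alternately in $A\setminus C$ and $B\setminus C$. It is fixed by $c$ exactly when the $s_j$ define a chain in $C$ starting at $c$. By the claim, we can choose the $s_j$ one after the other so that this is a chain in $C_n$. Such a segment therefore has at most $2n$ edges, and by Lemma \ref{l-finite} there are finitely many choices for each edge given the previous ones. So $\Fix(c)$ is finite.
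\end{proof}

\section{Subgroups of $G$}\label{s-subgroups}

In this section we only use properties (G1)--(G3). The group $G$ acts on $T$ on the left, without inversions. In particular, a subgroup which preserves a finite non-empty set of vertices fixes a vertex. For $H\le G$, we denote by $H_v$ and $H_e$ the stabilisers in $H$ of a vertex $v$ and of an edge $e$.

Since $G_v$ is conjugate to $A$ or $B$, it makes sense to say that $H_v$ is large. By (G1), a subgroup of an edge stabiliser is large, at either endpoint, if and only if it is not cyclic. Given $H$, we say that an edge $e$ with endpoints $v$ and $w$ \emph{descends from $v$ to $w$} if $H_v$ is large and $H_v\ne H_e$.

\begin{lem}[Descent Lemma]\label{l-descent}
Let $H\le G$, and assume that $e$ descends from $v$ to $w$. Then:
\begin{enumerate}[(i)]
\item $\langle k,H_e\rangle=G_w$ for every $k\in G_w\setminus G_e$;
\item the group $H_e$ is not cyclic;
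\item the group $H_e$ fixes no edge at $w$ other than $e$.
\end{enumerate}
Consequently, if $H_v$ is large for one vertex $v$, then it is large for every vertex.
\end{lem}
\begin{proof}
Assertion (i) is (G2) for $L=H_v$, up to conjugation. It implies (ii), because $G_w$ is not finitely generated.

Suppose that $H_e$ fixes an edge $ae$, with $a\in G_w\setminus G_e$. Then $G_{ae}\le G_e$, since for $k\in G_{ae}\setminus G_e$ assertion (i) would give $G_w\le G_{ae}$. Thus $aG_ea^{-1}\le G_e$, and $G_e$ fixes $a^{-n}e$ for all $n\ge0$. These edges are distinct, as $G_e$ is root-closed in $G_w$. This contradicts (G3), and proves (iii).

Finally, if $H_v$ is large and $e$ is any edge at $v$, then either $H_e=H_v$ or (ii) applies. In both cases $H_e$ is not cyclic, so the stabiliser of the other endpoint is large.
\end{proof}

\begin{prop}\label{p-large}
Let $H$ be a proper subgroup of $G$. If some $H_v$ is large, then $H$ fixes a vertex.
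\end{prop}
\begin{proof}
All vertex stabilisers in $H$ are large. No edge descends in both directions: otherwise, by Lemma \ref{l-descent}(i), the group $H$ would contain the stabilisers in $G$ of both endpoints, and these generate $G$. Hence if $e$ descends to $w$, we have $H_w=H_e$. By Lemma \ref{l-descent}(iii), every other edge at $w$ then descends from $w$.

Call a vertex a \emph{summit} if no edge descends to it. Summits exist. Indeed, if we start at any vertex $v$ and follow descending edges backwards, the stabilisers strictly increase. So we visit distinct vertices, all fixed by $H_v$, and the process stops by (G3).

Let $u$ and $u'$ be summits. No edge of the segment $[u,u']$ descends in either direction, since the descent would propagate along the segment to $u$ or to $u'$. Therefore $H_u=H_{u'}$. It follows from (G3) that there are finitely many summits. They are permuted by $H$, so $H$ fixes a vertex.
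\end{proof}

\begin{prop}\label{p-subgroups}
Every proper subgroup $H$ of $G$ is a free product of a free group and of conjugates of subgroups of $P$.
\end{prop}
\begin{proof}
If $H$ fixes a vertex, this is Kurosh's theorem. Otherwise, by Proposition \ref{p-large}, every $H_v$ is cyclic or lies in a conjugate of a factor of $G_v$.

Let $e$ be an edge with $H_e\ne\{1\}$, and let $v$ be an endpoint. Since $G_e$ is pure in $G_v$, the group $H_v$ is cyclic. Since $G_e$ is root-closed, $H_v=H_e$. Thus, in a connected component of the union of such edges, all vertices have the same non-trivial stabiliser. The component is finite by (G3). Its setwise stabiliser in $H$ therefore fixes one of its vertices, and equals that common stabiliser.

Collapse each of these components to a vertex. We get an action of $H$ on a tree, without inversions and with trivial edge stabilisers, in which every vertex stabiliser is cyclic or conjugate to a subgroup of $P$. The conclusion follows from Bass--Serre theory \cite{Serre}.
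\end{proof}

\section{Simplicity and finite generation}\label{s-simple}

Applying the last assertion of the Descent Lemma to $H=G_v$, we see that
\begin{equation}\label{e-meet}
G_v\cap G_u\neq\{1\}\quad\text{for all vertices $u$ and $v$.}
\end{equation}

\begin{prop}\label{p-simple}
The group $G$ is simple.
\end{prop}
\begin{proof}
Suppose that $N$ is a non-trivial proper normal subgroup. The vertices fixed by $N$ form a finite $G$-invariant set, which must be empty because $G$ fixes no vertex. By Proposition \ref{p-large}, no $N_v$ is large. But a non-trivial normal subgroup of $A$ or $B$ is large, as one sees by conjugating one of its elements by a letter whose type does not occur in it. So $N_v=\{1\}$ for every $v$.

Take $g\in N\setminus\{1\}$ and a vertex $v$. By \eqref{e-meet}, some $c\neq1$ fixes $v$ and $g^{-1}v$. Then $gcg^{-1}c^{-1}\in N_v$, so that $g$ commutes with $c$. Hence $g$ preserves the finite set $\Fix(c)$ and fixes a vertex, a contradiction.
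\end{proof}

\begin{prop}\label{p-two}
The group $G$ is $2$-generated.
\end{prop}
\begin{proof}
Let $g\in G$ be hyperbolic on $T$, and let $v$ be a vertex. Choose $c\ne1$ fixing $v$ and $g^{-1}v$, and set $H=\langle g,c\rangle$. The group $H_v$ contains $c$ and $gcg^{-1}$. Since $c$ fixes an edge at $v$, the group $H_v$ is not conjugate into a factor of $G_v$.

Edge stabilisers are root-closed in vertex stabilisers, so an element of $G_v$ has the same fixed vertices as its non-trivial powers. If $H_v$ were cyclic we would thus have $\Fix(c)=\Fix(gcg^{-1})=g\,\Fix(c)$, and $g$ would fix a vertex. So $H_v$ is large, and $H=G$ by Proposition \ref{p-large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-embed}]
The group $G$ is left-orderable by (G1) and Theorem \ref{t-BG}. In view of Propositions \ref{p-subgroups}, \ref{p-simple} and \ref{p-two}, only malnormality remains to be checked. By (G1), a non-trivial element of $P$ fixes exactly one vertex of $T$, the one stabilised by $A$. So $P\cap gPg^{-1}\ne\{1\}$ implies $g\in A$, and then $g\in P$ because $P$ is a free factor of $A$.
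\end{proof}

\begin{proof}[Proof of Theorem \ref{t-free}]
For $P=\{1\}$, all proper subgroups of $G$ are free. It remains to produce continuum many isomorphism classes. Let $a,a'$ be generators of two factors of $A$, let $b,b'$ be generators of two factors of $B$, and set $L=\langle b,b'\rangle$. Two applications of (G2) show that $G=\langle a,b,b'\rangle$.

Pure subgroups contain no letter, so the task $(L,a,a')$ is performed at each of its occurrences. By \eqref{e-task}, the first occurrence expresses $a'$ as a word $W$ in $a,b,b'$. At each later occurrence we are free to replace $l_3$ by $l_3^{-1}$, and so to impose either of the two relations
\[W=l_1^{-1}a^{-\varepsilon}l_3^{\pm1}a^{\varepsilon}l_2^{-1}\]
between $a,b,b'$. They cannot both hold in $G$, since $B$ embeds in $G$ and $l_3^2\ne1$. Making all other choices by a fixed rule, we get continuum many groups $G$, with pairwise distinct sets of relations between $a,b,b'$. A countable group has countably many generating triples, and the theorem follows.
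\end{proof}

\begin{proof}[Proof of Corollary \ref{c-dim}]
Since $B$ and $C$ are free, the Mayer--Vietoris sequence gives $\cd G\le\max\{2,\cd P\}$. Conversely $G$ contains $P$, and it is not free, so that $\cd G\ge2$ by the Stallings--Swan theorem. For the last assertion take $P=\Z^d$.
\end{proof}

\begin{rem}\label{r-fp}
The group $G$ is not finitely presented. Indeed, the occurrences of the task $(L,a,a')$ above provide infinitely many elements $y_3y_1^{-1}y_2^{-1}$ which are independent in $H_1(C)$. Their images in $H_1(A)\oplus H_1(B)$ lie in the subgroup generated by the classes of $a'$, $b$ and $b'$. By the Mayer--Vietoris sequence, $H_2(G)$ has infinite rank.
\end{rem}

\section{Actions on the circle}\label{s-circle}

\begin{proof}[Proof of Theorem \ref{t-circle}]
By (G1) we can order the edges at each vertex of $T$ in a $G$-invariant way. Let $E$ be the $G$-orbit of an end of $T$. Orient each triple of distinct ends by the cyclic order of the three edges at the centre of their tripod. This is the usual circular order on the ends of a planar tree, and it is $G$-invariant. For an oriented edge $e$, the set $E_e$ of ends in $E$ lying beyond $e$ is an arc. It is non-empty, since every ray contains edges from both $G$-orbits of oriented edges.

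As $E$ is countable, the standard dynamical realisation (see \cite{Cal}) gives an action of $G$ on the circle by orientation-preserving homeomorphisms, with an equivariant embedding of $E$ that respects the circular order.

\begin{claim}
This action has no global fixed point.
\end{claim}
\begin{proof}[Proof of Claim]
Otherwise we cut the circle at the fixed point, which is not in $E$, and obtain an invariant linear order on $E$. Take three edges issuing from a vertex, and an end beyond each of them. The arc $E_e$ containing the middle end has a strict upper bound in $E$. Applying this at vertices of both types and using invariance, we see that every $E_e$ has a strict upper bound in $E$. This is absurd, because $E$ is the union of two such arcs.
\end{proof}

The group $G$ is infinite and simple, so the action has no finite orbit. It is therefore semi-conjugate to a minimal action \cite[Propositions 5.6 and 5.8]{Ghys}, which is faithful by simplicity.
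\end{proof}

\end{document}
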